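\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{eg}[thm]{Example}
\newtheorem*{Rels}{Related Works}
\newtheorem*{Out}{Outline of the paper}
\newtheorem*{NoCon}{Notation and Conventions}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Auteq}{Auteq}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\GL}{GL}
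\DeclareMathOperator{\MH}{MH}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\Widim}{Widim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hcat}{h_{\mathrm{cat}}}
\newcommand{\thom}{\hom^{\bullet}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\CB}{\mathbb{C}}
\newcommand{\RB}{\mathbb{R}}
\newcommand{\QB}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\JC}{\mathcal{J}}
\newcommand{\KC}{\mathcal{K}}
\newcommand{\RC}{\mathcal{R}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\VC}{\mathcal{V}}

\title[Mean dimension, free subgroups, and categorical entropy]{Supports of Fourier--Mukai Kernels and Categorical Entropy: Mean Dimension and a Tits Alternative}
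\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves a Gromov--Yomdin type formula for Fourier--Mukai functors on arbitrary smooth projective varieties.
The support of the kernel defines a topological dynamical system.
We show that the categorical entropy of the functor twisted by the $m$-th power of an ample line bundle is, up to a bounded error, $\log m$ times half the mean dimension of this system.

We then prove that every smooth projective variety with a non-standard autoequivalence has a non-abelian free group of autoequivalences in which all nontrivial elements have positive categorical entropy.
The same holds inside any normal subgroup of the autoequivalence group.
It follows that the autoequivalence group is virtually solvable or contains a non-abelian free group.

Finally, we characterize the varieties admitting an autoequivalence of positive categorical entropy: they are those for which the group of components of the autoequivalence group is not virtually nilpotent.
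\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Let $X$ be a smooth complex projective variety.
An exact autoequivalence of $D^b(X)$ is called \emph{standard} if it belongs to the subgroup
\[
A(X)=(\Pic(X)\rtimes\Aut(X))\times\ZZ[1]\subset\Auteq(X).
\]
If $K_X$ or $-K_X$ is ample, there are no others \cite{BO}.
Non-standard autoequivalences come from many sources, such as Poincar\'e bundles, spherical objects, and flops, and there is no classification of them.
We are interested in the dynamical properties that they all share.

Dimitrov, Haiden, Katzarkov, and Kontsevich \cite{DHKK} attached to an endofunctor $\Phi$ its \emph{categorical entropy} $\hcat(\Phi)$.
For $f\in\Aut(X)$, Kikuta and Takahashi \cite{KT} deduced from the theorem of Gromov and Yomdin \cite{Gro03,Yom} that $\hcat(f^*)$ is the topological entropy $\htop(f)$.
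Two questions have guided much of the later work.

The first asks what the Gromov--Yomdin theorem becomes for a general Fourier--Mukai functor.
Kikuta and Takahashi conjectured that $\hcat(\Phi)$ is the logarithm of the spectral radius of an autoequivalence $\Phi$ on the numerical Grothendieck group $N(X)$.
Yoshida \cite{Yos} recently proved this when the Albanese morphism of $X$ is finite.
In general it is false \cite{Fan18,Ouc,Mat}.

The second asks which varieties have an autoequivalence of positive categorical entropy.
For automorphisms of surfaces, the corresponding question was studied by Cantat \cite{Can}.
Yoshida \cite{Yos} answered the categorical question for varieties with finite Albanese morphisms, using Kawamata's structure theorem and an explicit construction on abelian varieties.

The purpose of this paper is to treat both questions without any assumption on $X$.
We use the support of the Fourier--Mukai kernel in place of its numerical class.

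\subsection{Results}

Let $\Phi$ be a Fourier--Mukai endofunctor of $D^b(X)$ with kernel $K$.
We regard $\Supp K\subset X\times X$ as a multivalued map, and consider the compact space of its orbits
\[
\Omega_\Phi=\{(x_i)\in X^{\ZZ}\mid (x_i,x_{i+1})\in\Supp K\text{ for all }i\}
\]
together with the shift.
This space is nonempty if $\Phi$ is an equivalence, and for $\Phi=f_*$ with $f\in\Aut(X)$ we recover the system $(X,f)$.
In general its topological entropy can be infinite.
Its size is then measured by Gromov's \emph{mean dimension} $\mdim(\Omega_\Phi)$, the number of real parameters per unit of time (see Definition~\ref{dfn:mdim}).

Write $\MM_L$ for tensoring by a line bundle $L$.
Our first result compares the two topological invariants with categorical entropy.

\begin{introthm}[See Theorem~\ref{thm:mdim}]\label{intro:A}
Let $\Phi$ be a Fourier--Mukai endofunctor of $D^b(X)$ with $\Omega_\Phi\neq\varnothing$, and let $L$ be an ample line bundle.
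As $m\to\infty$,
\[
\hcat(\Phi\circ\MM_L^m)=\tfrac12\mdim(\Omega_\Phi)\log m+O(1).
\]
Moreover, $\htop(\Omega_\Phi)\leq\liminf_{m\to\infty}\hcat(\Phi\circ\MM_L^m)$.
\end{introthm}

The kernel is an arbitrary complex, and may even have class zero in $K$-theory.
The formula also applies where the conjecture of Kikuta and Takahashi fails (see Example~\ref{eg:spherical}).

Next, we study groups of autoequivalences.
The following is our main result.

\begin{introthm}[See Theorem~\ref{thm:free} and Corollary~\ref{cor:free}]\label{intro:B}
Let $\Gamma\subset\Auteq(X)$ be a subgroup normalized by $\MM_L$ for some ample line bundle $L$.
If $\Gamma$ contains a non-standard autoequivalence, then it contains a free group of rank two all of whose nontrivial elements have positive categorical entropy.
\end{introthm}

The hypothesis on $\Gamma$ holds for $\Auteq(X)$, its normal subgroups, and its subgroups of finite index.
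We may take $L$ very ample, and we find $\Psi\in\Gamma$ such that large powers of $A=\MM_L$ and $B=\Psi^{-1}\MM_L\Psi$ generate a free group.
There is an integer $d\geq1$ such that
\[
\hcat(B^{m_{2k}}A^{m_{2k-1}}\cdots B^{m_2}A^{m_1})=d\sum_{i=1}^{2k}\log\abs{m_i}+O(k)
\]
uniformly for all exponents of sufficiently large absolute value.
The free group of Theorem~\ref{intro:B} also moves every stability condition with a mass--Hom bound at least linearly in the word length (see Corollary~\ref{cor:stab}).

The proof rests on an estimate for the total cohomology of $M\otimes L^m$ that is uniform in the complex $M$ (see Proposition~\ref{prop:uniform}).
Its main term is a sum of lengths of cohomology sheaves, without signs.
No cancellation can occur in this term, which makes a ping-pong argument possible.

\begin{introthm}[See Theorem~\ref{thm:tits}]\label{intro:C}
Let $\Gamma$ be $\Auteq(X)$, or more generally any subgroup normalized by $\MM_L$ for some ample $L$.
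Then $\Gamma$ is virtually solvable or contains a non-abelian free group.
\end{introthm}

Finally, we answer the second question.
Let $\Auteq^0(X)=\Pic^0(X)\rtimes\Aut^0(X)$ be the identity component of $\Auteq(X)$, which is a normal subgroup \cite{Rou}.

\begin{introthm}[See Theorem~\ref{thm:zero}]\label{intro:D}
For a smooth projective variety $X$, the following are equivalent.
\begin{enumerate}
\item There is $\Phi\in\Auteq(X)$ with $\hcat(\Phi)>0$.
\item There is a non-standard autoequivalence of $D^b(X)$, or an automorphism of $X$ with positive topological entropy.
\item The group $\Auteq(X)/\Auteq^0(X)$ is not virtually nilpotent.
\end{enumerate}
These conditions hold whenever $X$ has a Fourier--Mukai partner not isomorphic to $X$.
\end{introthm}

\begin{Rels}
Positive categorical entropy was obtained by composing spherical twists with line bundles in the works of Fan \cite{Fan18}, Ouchi \cite{Ouc}, and Mattei \cite{Mat}.
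Yoshida treated hyperk\"ahler manifolds in \cite{YosHK} and varieties with finite Albanese morphisms in \cite{Yos}.
These results use an explicit description of the functor.
Fan \cite{Fan26} independently proved the conjecture of Kikuta and Takahashi for abelian varieties, by a uniform cohomology estimate specific to that setting.
He also identified the polynomial entropy of $\MM_L\circ f^*$ with the polynomial volume growth of $f$ when $\htop(f)=0$.

The study of a holomorphic map through the varieties of its finite orbits goes back to Gromov \cite{Gro03}; see Dinh--Sibony \cite{DS} for correspondences.
Mean dimension was introduced by Gromov \cite{Gro99} and developed by Lindenstrauss and Weiss \cite{LW}.
Gromov already considered subshifts defined by algebraic subvarieties, and our Proposition~\ref{prop:mdim} is an instance of his homological method.
The new point of Theorem~\ref{intro:A} is the comparison with categorical entropy.

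Free groups generated by two Dehn twists or two spherical twists were constructed by Keating \cite{Kea} and Kim \cite{Kim}, by ping-pong arguments with dimensions of Hom spaces.
Our argument follows this idea, with ample line bundles in the role of twists.
Favero \cite{Fav} and Kawatani \cite{Kaw} showed that a variety whose autoequivalences are all standard is determined by its derived category.
Uehara \cite{Ueh} divided surfaces into three types according to the supports of their Fourier--Mukai kernels.
The Tits alternative for $\Aut(X)$ is proved in \cite{CWZ,Din}, and we use it for Theorem~\ref{intro:C}.
Proposition~\ref{prop:uniform} was suggested by the pure resolutions of Eisenbud and Schreyer \cite{ES}, although its proof uses only the classical cohomology of general points in projective space.
\end{Rels}

\begin{Out}
Section~\ref{sec:prelim} collects facts on categorical entropy, supports, and mean dimension.
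Theorem~\ref{intro:A} is proved in Section~\ref{sec:mdim}.
In Section~\ref{sec:uniform} we establish the uniform estimate, and in Section~\ref{sec:free} we use it to prove Theorem~\ref{intro:B}.
Theorems~\ref{intro:C} and~\ref{intro:D} are deduced in Section~\ref{sec:applications}.
Section~\ref{sec:examples} contains examples.
\end{Out}

\begin{NoCon}
We use the following conventions.
\begin{itemize}
\item $X$ is a smooth connected projective variety over $\CB$ of dimension $n\geq1$. Points are closed, and subvarieties are closed and irreducible.
\item Functors, tensor products, duals, and restrictions of complexes are derived. The cohomology sheaves of $E$ are $\HC^i(E)$.
\item For a complex $E$ on a smooth projective variety $Y$, we put $b(E)=\sum_i\dim H^i(Y,E)$. We write $\thom(E,F)=b(E^\vee\otimes F)=\sum_i\dim\Hom(E,F[i])$.
\item Unless stated otherwise, $L$ is a very ample line bundle on $X$.
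\item The letters $c,C$ denote positive constants that may change from line to line.
\end{itemize}
\end{NoCon}

\section{Preliminaries}\label{sec:prelim}

\subsection{Categorical entropy}

By \cite[Theorem 4]{Orl}, the self-dual bundle $G=\bigoplus_{\abs j\leq n}L^j$ is a classical generator of $D^b(X)$.
We put
\[
\norm E\coloneqq\thom(G,E)=\sum_{\abs j\leq n}b(E\otimes L^j).
\]
The \emph{complexity} $\delta(G,E)$ is the least $k$ such that $E$ is a direct summand of an iterated extension of $k$ shifts of $G$.
The \emph{categorical entropy} of a Fourier--Mukai endofunctor $\Phi$ is $\hcat(\Phi)=\lim_k\frac1k\log\delta(G,\Phi^kG)$.
It is independent of the generator and invariant under conjugation.

\begin{thm}[{\cite[Section 2.3]{DHKK}}]\label{thm:DHKK}
There is a constant $C_0>0$ such that $C_0^{-1}\norm E\leq\delta(G,E)\leq C_0\norm E$ for all $E\in D^b(X)$.
In particular, $\hcat(\Phi)=\lim_k\frac1k\log\norm{\Phi^kG}$.
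\end{thm}

\begin{dfn}[\cite{CL}]
A \emph{rank function} is a function $s\geq0$ on isomorphism classes of objects that is invariant under shifts, is additive on direct sums, and satisfies $s(E)\leq s(E')+s(E'')$ for every exact triangle $E'\to E\to E''$.
\end{dfn}

Every rank function $s$ satisfies $s(E)\leq s(G)\delta(G,E)$, and therefore
\begin{equation}\label{eq:rank}
s(E)\leq C_0\,s(G)\norm E.
\end{equation}
For fixed $\Phi$ and $F$, this bounds each of $\norm{\Phi E}$, $\norm{E\otimes F}$, $\norm{E^\vee}$, $\thom(E,F)$, and $\thom(F,E)$ by a constant multiple of $\norm E$.
It also gives $\thom(\OO_x,E)\leq C\norm E$ with $C$ independent of $x$.
Applying it twice, we obtain $\thom(E,\Phi^kF)\leq C\norm{\Phi^kG}$ with $C$ independent of $k$, so that
\begin{equation}\label{eq:objects}
\limsup_{k\to\infty}\frac1k\log\thom(E,\Phi^kF)\leq\hcat(\Phi).
\end{equation}

\begin{lem}\label{lem:flag}
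Let $H_1,\dots,H_n\in\abs L$ be general, and put $X_j=H_1\cap\dots\cap H_j$ and $X_0=X$.
For every rank function $s$ and every $m\in\ZZ$,
\[
s(L^m)\leq\sum_{j=0}^n(1+\abs m)^js(\OO_{X_j}).
\]
In particular, $\norm{E\otimes L^m}\leq C(1+\abs m)^n\norm E$ for all $E$ and $m$.
\end{lem}
\begin{proof}
The exact sequences
\[
0\to\OO_{X_j}\otimes L^{a-1}\to\OO_{X_j}\otimes L^a\to\OO_{X_{j+1}}\otimes L^a\to0
\]
give $s(\OO_{X_j}\otimes L^m)\leq s(\OO_{X_j})+\abs m\max_{\abs a\leq\abs m}s(\OO_{X_{j+1}}\otimes L^a)$.
Since $X_n$ is finite, the first assertion follows by descending induction on $j$.
For the second, take $s(F)=\norm{E\otimes F}$.
\end{proof}

\subsection{Supports of Fourier--Mukai kernels}

A point $x$ lies in $\Supp E$ if and only if the fibre $E|_x$ is nonzero.
This is equivalent to each of $\thom(\OO_x,E)\neq0$ and $\thom(E,\OO_x)\neq0$.
In particular, $\Supp E^\vee=\Supp E$ and $\Supp(E\otimes F)=\Supp E\cap\Supp F$.

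For $\Phi=p_{2*}(K\otimes p_1^*(-))$, we put
\[
Z_\Phi\coloneqq\Supp K=\{(x,y)\mid y\in\Supp\Phi(\OO_x)\}.
\]
Every autoequivalence $\Phi$ is of this form \cite[Theorem 5.14]{Huy}.
The equality $\thom(\Phi\OO_x,\OO_y)=\thom(\OO_x,\Phi^{-1}\OO_y)$ shows that $Z_{\Phi^{-1}}$ is the transpose of $Z_\Phi$.

\begin{lem}\label{lem:support}
For every $E\in D^b(X)$, one has
\[
\Supp\Phi(E\otimes G)=\bigcup_{x\in\Supp E}\Supp\Phi(\OO_x).
\]
\end{lem}
\begin{proof}
The fibre of $\Phi(E\otimes G)$ at $y$ is $\mathbf R\Gamma(X,K|_{X\times\{y\}}\otimes E\otimes G)$.
As $G^\vee$ is a generator, this is nonzero if and only if $K|_{X\times\{y\}}\otimes E\neq0$.
The latter means that $(x,y)\in Z_\Phi$ for some $x\in\Supp E$.
\end{proof}

\begin{prop}[{\cite[Lemma 4.5, Corollaries 5.23 and 6.14]{Huy}}]\label{prop:standard}
An autoequivalence $\Phi$ is standard if and only if $\Supp\Phi(\OO_x)$ is finite for every $x\in X$.
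\end{prop}

\subsection{Mean dimension}

Embed $X$ in $\PP^N$ by $\abs L$.
We use the metric $\varrho(x,y)=(1-\abs{\langle\hat x,\hat y\rangle}^2)^{1/2}$, where $\hat x,\hat y\in\CB^{N+1}$ are unit vectors representing $x,y$.
Let $\Omega\subset X^\ZZ$ be a nonempty closed shift-invariant set.
For $k\geq0$, define a metric on $\Omega$ by
\[
\varrho_k(x,y)=\max_{i\in\ZZ}2^{-\operatorname{dist}(i,[0,k])}\varrho(x_i,y_i).
\]
This is the maximum of the pullbacks of $\varrho_0$ by the iterates $0,\dots,k$ of the shift.
A subset of a metric space is \emph{$\varepsilon$-separated} if its distinct points are at distance at least $\varepsilon$.

\begin{dfn}[\cite{Gro99,LW}]\label{dfn:mdim}
Let $\Widim_\varepsilon(\Omega,\varrho_k)$ be the least dimension of a finite simplicial complex that receives a continuous map from $\Omega$ with fibres of $\varrho_k$-diameter less than $\varepsilon$.
The \emph{mean dimension} of $\Omega$ is
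\[
\mdim(\Omega)=\lim_{\varepsilon\to0}\lim_{k\to\infty}\frac1k\Widim_\varepsilon(\Omega,\varrho_k).
\]
If $S_k(\varepsilon)$ is the largest size of an $\varepsilon$-separated subset of $(\Omega,\varrho_k)$, the \emph{topological entropy} is $\htop(\Omega)=\lim_{\varepsilon\to0}\limsup_k\frac1k\log S_k(\varepsilon)$.
\end{dfn}

Both are invariants of topological conjugacy.

\section{Mean dimension and categorical entropy}\label{sec:mdim}

In this section, we prove Theorem~\ref{intro:A}.
For a Zariski closed set $Z\subset X\times X$, put
\[
Z_k=\{(x_0,\dots,x_k)\in X^{k+1}\mid(x_{i-1},x_i)\in Z\text{ for }1\leq i\leq k\}.
\]
We compare both sides of the formula with the growth of $\dim Z_k$.

\subsection{The mean dimension of the space of orbits}

\begin{prop}[cf.\ \cite{Gro99}]\label{prop:mdim}
Let $\Omega\subset X^\ZZ$ be the space of orbits of $Z$.
If $\Omega\neq\varnothing$, then $\mdim(\Omega)=2\lim_k(\dim Z_k)/k$.
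\end{prop}
\begin{proof}
The limit exists because $Z_{k+l}$ embeds in $Z_k\times Z_l$.
The projection $\Omega\to Z_{k+2j}$ to the coordinates in $[-j,k+j]$ has fibres of $\varrho_k$-diameter less than $2^{-j}$.
Its target is triangulable, of real dimension $2\dim Z_{k+2j}$.
This proves the inequality $\leq$.

Let $\pi_k\colon\Omega\to X^{k+1}$ be the projection to the coordinates in $[0,k]$, with image $Y_k$.
By compactness, $Y_k$ is the intersection of the images of the middle projections $Z_{k+2j}\to Z_k$.
These form a decreasing sequence of Zariski closed sets, so $Y_k$ is Zariski closed, and $Y_0$ is the image of $Z_{2j_0}$ for some $j_0$.
A chain in the image of $Z_{k+2j_0}\to Z_k$ has both endpoints in $Y_0$, and hence belongs to $Y_k$.
Thus,
\[
D\coloneqq\dim Y_k\geq\dim Z_{k+2j_0}-2nj_0.
\]
Let $\omega$ be an ample class on $X^{k+1}$.
Since $Y_{k+2j}\to Y_k$ is surjective, $Y_{k+2j}$ contains a $D$-dimensional subvariety that is generically finite over its image.
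The pullback of $\omega^D$ to $Y_{k+2j}$ is therefore nonzero.
As $\Omega=\varprojlim_jY_{k+2j}$, continuity of \v Cech cohomology gives $\pi_k^*\omega^D\neq0$ in $\check H^{2D}(\Omega,\QB)$.

Embed $X$ smoothly in a Euclidean space, with a neighbourhood $U$ retracting onto $X$.
Choose $\varepsilon>0$ so small that the convex hull of every $\varrho$-ball of radius $\varepsilon$ lies in $U$.
This choice is independent of $k$.
Let $g\colon\Omega\to\Delta$ be a map to a finite simplicial complex with fibres of $\varrho_k$-diameter less than $\varepsilon$.
After subdividing $\Delta$, the preimage of each open star of a vertex has diameter less than $\varepsilon$.
After passing to a subcomplex, the interior of each maximal simplex meets $g(\Omega)$.
For each vertex $v$, choose a point $x^v$ in the preimage of its open star, and extend $v\mapsto\pi_k(x^v)$ affinely to a map $h$ on $\Delta$.

If $g(x)$ is interior to a simplex, then $\varrho_k(x,x^v)<\varepsilon$ for all vertices $v$ of that simplex.
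Hence $h$ takes values in $U^{k+1}$, and so does the linear homotopy from $\pi_k$ to $h\circ g$.
Retracting onto $X^{k+1}$, we see that $\pi_k$ factors through $\Delta$ up to homotopy.
Thus $\dim\Delta\geq2D$, which proves the inequality $\geq$.
\end{proof}

\subsection{Cohomology of chains of kernels}

\begin{setup}\label{setup:chain}
Fix a finite set $\SC$ of objects of $D^b(X\times X)$.
Let $K_1,\dots,K_k\in\SC$, with associated functors $\Phi_1,\dots,\Phi_k$.
On $X^{k+1}$, put $\KC=\bigotimes_{i=1}^kp_{i-1,i}^*K_i$.
Its support is
\[
T=\{(x_0,\dots,x_k)\mid(x_{i-1},x_i)\in Z_{\Phi_i}\text{ for all }i\},
\]
which we assume to be nonempty.
Write $L(m_0,\dots,m_k)=L^{m_0}\boxtimes\dots\boxtimes L^{m_k}$.
\end{setup}

Flat base change and the projection formula give
\begin{equation}\label{eq:chain}
b\bigl(\KC\otimes(E_0\boxtimes\dots\boxtimes E_k)\bigr)
=b\bigl(E_k\otimes\Phi_k(\cdots\Phi_2(E_1\otimes\Phi_1(E_0))\cdots)\bigr).
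\end{equation}
For $I\subset\{0,\dots,k\}$, let $p_I$ be the projection to $X^I$.
Let $J(T)$ be the set of $(j_i)\in\{0,\dots,n\}^{k+1}$ such that $\sum_{i\in I}j_i\leq\dim p_I(T)$ for every $I$.

\begin{prop}\label{prop:upper}
There is a constant $C$, depending only on $\SC$ and $L$, such that for all integers $m_0,\dots,m_k$,
\[
b\bigl(\KC\otimes L(m_0,\dots,m_k)\bigr)\leq C^{k+1}\max_{(j_i)\in J(T)}\prod_{i=0}^k(1+\abs{m_i})^{j_i}.
\]
\end{prop}
\begin{proof}
For each $i$, choose a general flag $X=X_{i,0}\supset\dots\supset X_{i,n}$ as in Lemma~\ref{lem:flag}.
The left-hand side of \eqref{eq:chain} is a rank function in each $E_i$.
Applying that lemma in each variable bounds $b(\KC\otimes L(m_0,\dots,m_k))$ by
\[
\sum_{(j_i)}b\bigl(\KC\otimes(\OO_{X_{0,j_0}}\boxtimes\dots\boxtimes\OO_{X_{k,j_k}})\bigr)\prod_{i=0}^k(1+\abs{m_i})^{j_i}.
\]
If $\sum_{i\in I}j_i>\dim p_I(T)$, then $p_I(T)$ misses $\prod_{i\in I}X_{i,j_i}$, because a general member of a base-point-free linear system cuts down dimension.
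Thus only the indices in $J(T)$ contribute.

The Koszul resolution gives $\norm{E\otimes\OO_{X_{i,j}}}\leq C\norm E$ with $C$ independent of the flags, and we also have $\norm{\Phi_iE}\leq C\norm E$.
By \eqref{eq:chain}, each coefficient in the sum is at most $C^{k+1}$.
There are $(n+1)^{k+1}$ terms, so the assertion follows.
\end{proof}

For the lower bound, we construct cohomology classes as cup products and detect them on fibres.
For a finite set $P\subset X^{k+1}$ and $l\geq1$, let $H_P(l)$ be the rank of the evaluation map of $H^0(X^{k+1},L(l,\dots,l))$ at the points of $P$.

\begin{prop}\label{prop:lower}
There is an integer $a\geq0$, depending only on $\SC$ and $L$, with the following property.
If $m>2a$ and $P\subset T$ is finite, then
\[
\thom\bigl(L^{a-m},\,\Phi_k\MM_L^m\cdots\Phi_1\MM_L^m(L^{-a})\bigr)\geq H_P(m-2a).
\]
\end{prop}
\begin{proof}
Choose $a$ such that, for each $K\in\SC$, the cohomology sheaves of $K'=K\otimes L(a,a)$ are globally generated and have no higher cohomology.
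Then $H^t(X\times X,K')=H^0(X\times X,\HC^t(K'))$ for all $t$.
Given $p\in\Supp K$, let $t$ be the largest integer with $\HC^t(K')_p\neq0$.
Then $H^t(K'|_p)$ is the ordinary fibre of $\HC^t(K')$ at $p$.
It is nonzero, and $H^t(X\times X,K')$ surjects onto it.
Hence the restriction map
\[
H^*(X\times X,K')\longrightarrow H^*(K'|_p)
\]
is nonzero for every $p\in\Supp K$.

For each $i$, choose $u_i\in H^*(X\times X,K_i')$, not necessarily homogeneous, with nonzero restriction to $(z_{i-1},z_i)$ for every $z\in P$.
This only requires avoiding finitely many proper subspaces.
Consider the cup product
\[
u=p_{0,1}^*u_1\cup\dots\cup p_{k-1,k}^*u_k\in H^*\bigl(X^{k+1},\KC\otimes L(a,2a,\dots,2a,a)\bigr).
\]
By the K\"unneth formula, its restriction to any $z\in P$ is a tensor product of nonzero vectors, and so is nonzero.

Put $l=m-2a$.
If $f\in H^0(X^{k+1},L(l,\dots,l))$ satisfies $fu=0$, then $f$ vanishes on $P$.
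The map $f\mapsto fu$ therefore has rank at least $H_P(l)$.
Its target is the cohomology of $\KC\otimes L(m-a,m,\dots,m,m-a)$, and we conclude by \eqref{eq:chain}.
\end{proof}

We give $X^{k+1}$ the metric $\max_i\varrho(x_i,y_i)$.

\begin{lem}\label{lem:hilbert}
Let $l\geq1$.
\begin{enumerate}
\item Every subvariety $V\subset X^{k+1}$ contains a finite set $P$ with $H_P(l)\geq(l/n)^{\dim V}$.
\item Suppose that $X$ has a partition into $Q$ sets of diameter less than $\varepsilon$.
Every $\varepsilon$-separated set $P\subset X^{k+1}$ satisfies
\[
H_P(l)\geq\abs P\bigl(1+Qe^{-l\varepsilon^2/4}\bigr)^{-(k+1)}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) Choose $t_i\in H^0(X,L)$ not vanishing identically on $p_i(V)$.
The functions $p_i^*(t/t_i)$ with $t\in H^0(X,L)$ generate $\CB(V)$, so we can choose a transcendence basis among them.
At most $n$ of its members come from any one factor.
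The monomials in this basis with all exponents at most $l/n$ are linearly independent, and there are at least $(l/n)^{\dim V}$ of them.
After multiplication by $\prod_ip_i^*t_i^l$, they are restrictions of sections of $L(l,\dots,l)$.
They remain linearly independent on a suitable finite subset of $V$.

(2) For $z\in P$, put $v_z=\bigotimes_i\hat z_i^{\otimes l}$, and let $\mathsf G$ be the Gram matrix of these unit vectors.
Linear forms on the tensor product define sections of $L(l,\dots,l)$, so $H_P(l)\geq\rk\mathsf G$.
The Cauchy--Schwarz inequality for the eigenvalues gives
\[
\rk\mathsf G\geq\frac{(\Tr\mathsf G)^2}{\Tr(\mathsf G^2)}=\frac{\abs P^2}{\sum_{z,z'}\abs{\mathsf G_{zz'}}^2},
\qquad
\abs{\mathsf G_{zz'}}^2=\prod_i\bigl(1-\varrho(z_i,z_i')^2\bigr)^l.
\]
Fix $z$.
Assign to $z'\in P$ the word whose $i$-th letter is $*$ if $\varrho(z_i,z_i')<\varepsilon/2$, and is otherwise the member of the partition containing $z_i'$.
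This assignment is injective because $P$ is $\varepsilon$-separated.
Each letter other than $*$ contributes a factor at most $e^{-l\varepsilon^2/4}$ to $\abs{\mathsf G_{zz'}}^2$.
Summing over all words gives $\sum_{z'}\abs{\mathsf G_{zz'}}^2\leq(1+Qe^{-l\varepsilon^2/4})^{k+1}$, as required.
\end{proof}

\subsection{Proof of the Gromov--Yomdin type formula}

\begin{thm}\label{thm:mdim}
Let $\Phi$ be a Fourier--Mukai endofunctor with $\Omega_\Phi\neq\varnothing$, and let $L$ be ample.
\begin{enumerate}
\item $\hcat(\Phi\circ\MM_L^m)=\frac12\mdim(\Omega_\Phi)\log m+O(1)$ as $m\to\infty$.
\item $\htop(\Omega_\Phi)\leq\liminf_{m\to\infty}\hcat(\Phi\circ\MM_L^m)$.
\end{enumerate}
\end{thm}
\begin{proof}
If $L^e$ is very ample, it suffices to prove the assertions for $L^e$ and the functors $\Phi\circ\MM_L^j$ with $0\leq j<e$, whose kernels all have support $Z=Z_\Phi$.
Thus, we may assume that $L$ is very ample.
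Put $\Phi_{(m)}=\Phi\circ\MM_L^m$ and $\mu=\lim_k(\dim Z_k)/k$.
By Proposition~\ref{prop:mdim}, $\mu=\frac12\mdim(\Omega_\Phi)$.

We use Setup~\ref{setup:chain} with $\Phi_i=\Phi$ for all $i$, so that $T=Z_k$.
By \eqref{eq:chain} and Proposition~\ref{prop:upper}, for $m\geq1$,
\begin{align*}
\norm{\Phi_{(m)}^kG}&=\sum_{\abs i,\abs j\leq n}b\bigl(\KC\otimes L(m+i,m,\dots,m,j)\bigr)\\
&\leq C^{k+1}(1+m+n)^{\dim Z_k}.
\end{align*}
Hence $\hcat(\Phi_{(m)})\leq\mu\log(1+m+n)+\log C$.
For $m>2a$, Proposition~\ref{prop:lower}, Lemma~\ref{lem:hilbert}(1), and \eqref{eq:objects} give $\hcat(\Phi_{(m)})\geq\mu\log((m-2a)/n)$.
This proves (1).

Fix $\varepsilon>0$, choose $j$ with $2^{-j}<\varepsilon$, and choose $Q$ as in Lemma~\ref{lem:hilbert}(2).
An $\varepsilon$-separated subset of $(\Omega_\Phi,\varrho_k)$ projects injectively to an $\varepsilon$-separated subset of $Z_{k+2j}$.
Using Lemma~\ref{lem:hilbert}(2) in the preceding argument, we obtain
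\[
\hcat(\Phi_{(m)})\geq\limsup_{k\to\infty}\frac1k\log S_k(\varepsilon)-\log\bigl(1+Qe^{-(m-2a)\varepsilon^2/4}\bigr).
\]
Letting $m\to\infty$ and then $\varepsilon\to0$ proves (2).
\end{proof}

The lower bound also gives an explicit autoequivalence of positive entropy from any non-standard one.

\begin{cor}\label{cor:explicit}
Let $\Phi\in\Auteq(X)$ be non-standard.
Then
\[
\hcat(\Phi^{-1}\circ\MM_L^m\circ\Phi\circ\MM_L^m)\geq\log m-C
\]
for all sufficiently large $m$.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:standard}, some $\Supp\Phi(\OO_x)$ contains a curve $V$.
For the sequence $\Phi,\Phi^{-1},\dots,\Phi,\Phi^{-1}$ of length $2k$, the set $T$ contains the $k$-dimensional subvariety $\{x\}\times V\times\{x\}\times\dots\times V\times\{x\}$.
Apply Proposition~\ref{prop:lower}, Lemma~\ref{lem:hilbert}(1), and \eqref{eq:objects}.
\end{proof}

\section{A uniform estimate for total cohomology}\label{sec:uniform}

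Proposition~\ref{prop:lower} requires all powers of $L$ to be positive.
To construct a free group, we need an estimate that allows both signs.

For a subvariety $V\subset X$ with generic point $\eta$, and $E\in D^b(X)$, put
\[
\beta_V(E)=\sum_i\dim_{\CB(V)}H^i(E|_\eta),\qquad
\ell_V(E)=\sum_i\operatorname{length}_{\OO_{X,\eta}}\HC^i(E)_\eta.
\]
Thus $\beta_V(E)$ is the total rank of the minimal free complex representing $E_\eta$, and it is positive if and only if $V\subset\Supp E$.
For every $x\in V$, semicontinuity gives
\begin{equation}\label{eq:beta}
\beta_V(E)\leq\beta_x(E)=\thom(\OO_x,E),
\end{equation}
with equality for general $x\in V$.

\begin{lem}\label{lem:local}
If $\ell_V(M)<\infty$, then for every $E\in D^b(X)$,
\[
2^{-n}\beta_V(M)\beta_V(E)\leq\ell_V(M\otimes E)\leq\ell_V(M)\beta_V(E).
\]
\end{lem}
\begin{proof}
The complex $(M\otimes E)_\eta$ is an iterated extension of $\beta_V(E)$ shifts of $M_\eta$, which gives the second inequality.
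It is also an iterated extension of $\ell_V(M\otimes E)$ shifts of the residue field, whose Koszul resolution has total rank at most $2^n$.
Since $\beta_V(M\otimes E)=\beta_V(M)\beta_V(E)$, the first inequality follows.
\end{proof}

Fix $1\leq d\leq n$.
For $M\in D^b(X)$ with $\dim\Supp M\leq d$ and for $m\neq0$, put
\[
e_d(M)=\sum_{\dim V=d}(L^d\cdot V)\,\ell_V(M),\qquad q_m=\binom{\abs m+d-1}{d}.
\]
Note that $q_m\geq\max\{\abs m,\abs m^d/d!\}$.

\begin{prop}\label{prop:uniform}
There is a constant $C$, depending only on $d$, such that
\[
\bigl|b(M\otimes L^m)-q_m\,e_d(M)\bigr|\leq C\frac{q_m}{\abs m}\norm M
\]
for every $m\neq0$ and every $M\in D^b(X)$ with $\dim\Supp M\leq d$.
In particular, $e_d(M)\leq(C+1)\norm M$.
\end{prop}
\begin{proof}
\noindent\textbf{Step 1: Reduction to projective space.}
Choose $d+1$ sections of $L$ with no common zero on $\Supp M$.
They define a morphism $\pi\colon U\to\PP^d$ on a neighbourhood of $\Supp M$, which is finite on $\Supp M$.
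The complex $M'=\pi_*(M|_U)$ has coherent cohomology sheaves $\pi_*\HC^i(M)$, and $b(M'(j))=b(M\otimes L^j)$ for all $j$.
Comparing Hilbert polynomials gives $\sum_i\rk\HC^i(M')=e_d(M)$.

\noindent\textbf{Step 2: Comparison of $\OO(m)$ with general points.}
Let $m\geq1$, so that $q_m=h^0(\PP^d,\OO(m-1))$.
Choose a set $P$ of $q_m$ general points of $\PP^d$.
Then no nonzero form of degree $m-1$ vanishes on $P$, and all $\HC^i(M')$ are locally free near $P$.
Define $\JC$ by
\[
0\to\JC\to\OO(m)\to\OO_P\to0.
\]
For $0\leq p\leq d$, the sheaf $\OO(m-p)$ has no higher cohomology.
The map $H^0(\OO(m-p))\to H^0(\OO_P)$ is bijective for $p=1$.
Multiplying by a linear form that has no zero on $P$, we see that it is surjective for $p=0$ and injective for $p\geq1$.
Therefore,
\[
b(\JC(-p))=\bigl|h^0(\OO(m-p))-h^0(\OO(m-1))\bigr|\leq d\binom{m+d-1}{d-1}=d^2\frac{q_m}{m}.
\]

By Beilinson's resolution of the diagonal \cite{Bei}, $\JC$ is an iterated extension of shifts of the objects $\mathbf R\Gamma(\JC(-p))\otimes\Omega_{\PP^d}^p(p)$ for $0\leq p\leq d$.
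With $W=H^0(\PP^d,\OO(1))$, there is an exact sequence
\[
0\to\Omega_{\PP^d}^p(p)\to\Lambda^pW\otimes\OO\to\Lambda^{p-1}W\otimes\OO(1)\to\dots\to\OO(p)\to0.
\]
Consequently, every rank function $s$ on $D^b(\PP^d)$ satisfies
\[
\abs{s(\OO(m))-s(\OO_P)}\leq s(\JC)\leq C\frac{q_m}{m}\sum_{j=0}^ds(\OO(j)),
\]
where $C$ depends only on $d$.

\noindent\textbf{Step 3: Conclusion.}
Apply this to $s(F)=b(M'\otimes F)$ and to $s(F)=b(M'\otimes F^\vee)$.
In both cases, $s(\OO_P)=q_me_d(M)$ and $\sum_{j=0}^ds(\OO(j))\leq\norm M$.
We obtain the estimate for $m$ and for $-m$, respectively.
The last assertion follows from the case $m=1$.
\end{proof}

\section{Free groups of autoequivalences}\label{sec:free}

We now prove Theorem~\ref{intro:B}.
Replacing the given ample line bundle by a power, we may assume that it is very ample.

\subsection{Supports of maximal dimension}

\begin{setup}\label{setup:group}
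Let $\Gamma\subset\Auteq(X)$ be normalized by $\MM_L$, with $\Gamma\not\subset A(X)$.
Let $\widetilde\Gamma$ be the group generated by $\Gamma$ and $\MM_L$, so that $\widetilde\Gamma/\Gamma$ is cyclic.
Put
\[
d=\max\{\dim\Supp\Phi(\OO_x)\mid\Phi\in\widetilde\Gamma,\ x\in X\}.
\]
By Proposition~\ref{prop:standard}, $d\geq1$.
Define
\[
\RC=\{0\neq R\in D^b(X)\mid\dim\Supp\Phi(R)\leq d\text{ for all }\Phi\in\widetilde\Gamma\}.
\]
This class contains every $\OO_x$.
It is preserved by $\widetilde\Gamma$ and by direct sums, and hence by tensoring with $G$.
Let $\VC$ be the set of $d$-dimensional subvarieties contained in the support of an object of $\RC$.
For $\Theta\in\widetilde\Gamma$, put
\[
\VC_\Theta=\{V\in\VC\mid V\times W\subset Z_\Theta\text{ for some }W\in\VC\}.
\]
\end{setup}

The set $\VC$ may be infinite, and we will not need any bound on the degrees of its members.

\begin{lem}\label{lem:square}
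There are $\Psi\in\Gamma$ and $V\in\VC$ with $V\times V\subset Z_\Psi$.
In particular, $\VC_\Psi$ and $\VC_{\Psi^{-1}}$ are nonempty.
\end{lem}
\begin{proof}
Choose $\Phi\in\widetilde\Gamma$ and $z\in X$ such that $\Supp\Phi(\OO_z)$ has a $d$-dimensional component $V$.
For $x\in V$, we have $z\in\Supp\Phi^{-1}(\OO_x)$.
By Lemma~\ref{lem:support},
\[
V\subset\Supp\Phi\bigl(\Phi^{-1}(\OO_x)\otimes G\bigr)=\bigcup_{\abs j\leq n}\Supp\bigl(\Phi\MM_L^j\Phi^{-1}(\OO_x)\bigr).
\]
Thus $V\times V$ is covered by the finitely many closed sets $Z_{\Phi\MM_L^j\Phi^{-1}}$.
Being irreducible, it lies in one of them.
For this $j$, the commutator $\Psi=\Phi\MM_L^j\Phi^{-1}\MM_L^{-j}$ belongs to $\Gamma$, and its kernel has the same support.
\end{proof}

\begin{lem}\label{lem:small}
Let $\Theta\in\widetilde\Gamma$ and $W\in\VC\setminus\VC_\Theta$.
Then $\dim\Supp\Theta(\OO_y)<d$ for some $y\in W$.
\end{lem}
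\begin{proof}
Choose $R\in\RC$ with $W\subset\Supp R$.
By Lemma~\ref{lem:support}, the sets $\Supp\Theta(\OO_y)$ for $y\in W$ all lie in the support of $\Theta(R\otimes G)\in\RC$.
This support has dimension at most $d$.
Let $V_1,\dots,V_s\in\VC$ be its $d$-dimensional components.
If the assertion fails, then $W$ is covered by the closed sets $\{y\in W\mid\{y\}\times V_i\subset Z_\Theta\}$.
Hence $W\times V_i\subset Z_\Theta$ for some $i$, contrary to $W\notin\VC_\Theta$.
\end{proof}

\subsection{The ping-pong argument}

Fix $\Psi$ as in Lemma~\ref{lem:square}.
For any $E\in D^b(X)$, define
\[
r(E)=\max_{V\in\VC}\beta_V(E),\qquad
\nu(E)=\sup_{R\in\RC}\frac{\thom(R,E)}{\norm R}.
\]
By \eqref{eq:rank} and \eqref{eq:beta}, $\nu(E)$ is finite, and the integers $\beta_V(E)$ are bounded by $C\norm E$.
Thus the maximum exists, and
\begin{equation}\label{eq:rbound}
r(E)\leq C\norm E.
\end{equation}
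For $\Phi\in\widetilde\Gamma$ and $R\in\RC$, we have $\thom(R,\Phi E)\leq\nu(E)\norm{\Phi^{-1}R}$.
Hence $\nu(\Phi E)\leq C\nu(E)$, with $C$ depending on $\Phi$.

\begin{lem}\label{lem:three}
There is a constant $C_1\geq1$ with the following property.
Let $\Theta\in\{\Psi,\Psi^{-1}\}$, $m\neq0$, and $E\in D^b(X)$.
Put $E'=\Theta(E\otimes L^m)$ and $\epsilon=C_1q_m\nu(E)/\abs m$.
\begin{enumerate}
\item $\nu(E')\leq C_1q_mr(E)+\epsilon$.
\item If $V,W\in\VC$ and $V\times W\subset Z_\Theta$, then $\beta_W(E')\geq2^{-n}q_m\beta_V(E)-\epsilon$.
\item If $W\in\VC\setminus\VC_{\Theta^{-1}}$, then $\beta_W(E')\leq\epsilon$.
\end{enumerate}
\end{lem}
\begin{proof}
All constants in this proof depend only on $X$, $L$, $d$, and $\Psi$.
For $R\in\RC$, the object $R^\vee\otimes E$ has support of dimension at most $d$, and
\[
\norm{R^\vee\otimes E}=\thom(R\otimes G,E)\leq\nu(E)\norm{R\otimes G}\leq C\nu(E)\norm R.
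\]
Therefore, Proposition~\ref{prop:uniform} gives
\begin{equation}\label{eq:key}
\bigl|\thom(R,E\otimes L^m)-q_me_d(R^\vee\otimes E)\bigr|\leq C\frac{q_m}{\abs m}\nu(E)\norm R.
\end{equation}

The $d$-dimensional components of $\Supp R$ belong to $\VC$.
By Lemma~\ref{lem:local} and the last assertion of Proposition~\ref{prop:uniform},
\[
e_d(R^\vee\otimes E)\leq e_d(R^\vee)r(E)\leq C\norm R\,r(E).
\]
Substituting this in \eqref{eq:key} and taking the supremum over $R$ bounds $\nu(E\otimes L^m)$.
As $\nu(E')\leq C\nu(E\otimes L^m)$, we obtain (1).

For $y\in W$, put $R_y=\Theta^{-1}(\OO_y)\in\RC$.
Then $\beta_y(E')=\thom(R_y,E\otimes L^m)$.
Moreover, $\norm{R_y}\leq C\norm{\OO_y}=C(2n+1)$ is bounded independently of $y$ and $W$.

In case (2), choose $y$ general, so that $\beta_y(E')=\beta_W(E')$.
Since $V\subset\Supp R_y$, Lemma~\ref{lem:local} gives $e_d(R_y^\vee\otimes E)\geq2^{-n}\beta_V(E)$.
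In case (3), Lemma~\ref{lem:small} provides $y\in W$ with $\dim\Supp R_y<d$.
Then $e_d(R_y^\vee\otimes E)=0$ and $\beta_W(E')\leq\beta_y(E')$.
In both cases, the assertion follows from \eqref{eq:key}.
\end{proof}

Put $\kappa=\max\{2^{n+2}C_1,\nu(\OO_X)\}$, and fix an integer $m_0>2^{n+1}C_1\kappa$.
For $\Theta\in\{\Psi,\Psi^{-1}\}$, let $\CC_\Theta$ be the class of objects $E$ such that
\[
\nu(E)\leq\kappa\,r(E)\quad\text{and}\quad r(E)=\beta_V(E)>0\text{ for some }V\in\VC_\Theta.
\]
Since $\beta_V(\OO_X)=1$ for every $V$, the object $\OO_X$ belongs to both classes.

\begin{prop}\label{prop:pingpong}
If $E\in\CC_\Theta$ and $\abs m\geq m_0$, then $E'=\Theta(E\otimes L^m)$ belongs to $\CC_{\Theta^{-1}}$, and
\[
r(E')\geq2^{-n-1}q_m\,r(E)\geq2r(E).
\]
\end{prop}
\begin{proof}
By the choice of $m_0$, the error in Lemma~\ref{lem:three} satisfies $\epsilon<2^{-n-1}q_mr(E)$.
Choose $V,W\in\VC$ with $\beta_V(E)=r(E)$ and $V\times W\subset Z_\Theta$.
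By part (2) of that lemma,
\[
r(E')\geq\beta_W(E')>2^{-n-1}q_mr(E)>\epsilon.
\]
Part (3) now shows that the maximum $r(E')$ is attained on $\VC_{\Theta^{-1}}$.
Part (1) gives
\[
\nu(E')\leq2C_1q_mr(E)\leq2^{n+2}C_1r(E')\leq\kappa\,r(E').
\]
Thus $E'\in\CC_{\Theta^{-1}}$.
Finally, $q_m\geq m_0\geq2^{n+2}$.
\end{proof}

Let $\Theta_1,\dots,\Theta_s$ be alternately $\Psi$ and $\Psi^{-1}$, beginning with either, and let $\abs{m_i}\geq m_0$.
Iterating the proposition from $\OO_X$ and using \eqref{eq:rbound}, we obtain
\begin{equation}\label{eq:growth}
\norm{\Theta_s\MM_L^{m_s}\cdots\Theta_1\MM_L^{m_1}(\OO_X)}\geq c\prod_{i=1}^s2^{-n-1}q_{m_i}\geq c\,2^s,
\end{equation}
where $c$ is independent of the word.

\subsection{Proof of the free subgroup theorem}

\begin{thm}\label{thm:free}
In Setup~\ref{setup:group}, let $\Psi$ and $m_0$ be as above, and put $A=\MM_L$ and $B=\Psi^{-1}\MM_L\Psi$.
There is a constant $C$ such that, for every $k\geq1$ and all integers $m_1,\dots,m_{2k}$ with $\abs{m_i}\geq m_0$, the word $w=B^{m_{2k}}A^{m_{2k-1}}\cdots B^{m_2}A^{m_1}$ satisfies
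\[
\hcat(w)\geq2k\log2,\qquad
\Bigl|\hcat(w)-d\sum_{i=1}^{2k}\log\abs{m_i}\Bigr|\leq Ck.
\]
In particular, $A^m$ and $B^m$ freely generate a free group for every $m\geq m_0$.
\end{thm}
\begin{proof}
We have $B^{m_2}A^{m_1}=(\Psi^{-1}\MM_L^{m_2})(\Psi\MM_L^{m_1})$, so \eqref{eq:growth} applies to all positive powers of $w$.
Together with \eqref{eq:objects}, it gives
\[
\hcat(w)\geq\sum_{i=1}^{2k}\log(2^{-n-1}q_{m_i}).
\]
This proves both lower bounds.

For the upper bound, apply Setup~\ref{setup:chain} to the sequence $\Psi,\Psi^{-1},\dots$ of length $2kp$.
Fix $x\in X$.
By repeated use of Lemma~\ref{lem:support}, the $i$-th coordinates of the chains in $T$ starting at $x$ lie in the support of an object of $\RC$.
Thus they lie in a closed set of dimension at most $d$.
Letting $x$ vary, we get $\dim p_I(T)\leq n+d\abs I$ for every $I$.
For $(j_i)\in J(T)$, the choice $I=\{i\mid j_i>d\}$ shows that $\sum_i\max\{j_i-d,0\}\leq n$.
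Hence \eqref{eq:chain} and Proposition~\ref{prop:upper} give
\[
\norm{w^pG}\leq C_w\,C^{2kp}\prod_{i=1}^{2k}(1+\abs{m_i})^{dp},
\]
where $C_w$ is independent of $p$, and $C$ is independent of both $w$ and $p$.
The upper bound follows on letting $p\to\infty$.

A nontrivial element of the abstract free group on $A^m,B^m$ is conjugate either to a nonzero power of a generator or to a word $w$ as above.
Its image in $\Auteq(X)$ is nontrivial, in the first case because $L$ is not torsion, and in the second because $\hcat(w)>0$.
\end{proof}

\begin{cor}\label{cor:free}
The elements $B^{-m_0}A^{m_0}$ and $B^{-2m_0}A^{2m_0}$ freely generate a subgroup $F\subset\Gamma$, and $\hcat(w)>0$ for every $w\in F\setminus\{1\}$.
If $\abs w$ is the word length in these generators and $E_0=\OO_X\oplus\Psi^{-1}(\OO_X)$, then $\norm{wE_0}\geq c\,2^{\abs w}$ for all $w\in F$.
\end{cor}
\begin{proof}
Since $A$ and $B$ have the same image in $\widetilde\Gamma/\Gamma$, both elements belong to $\Gamma$.
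Expand a reduced word of length $l\geq1$ in these elements into powers of $A$ and $B$.
Two adjacent powers may merge where consecutive letters meet, but they never cancel, because $m_0\neq2m_0$.
The result is an alternating product of at least $l+1$ nonzero powers of $A^{m_0}$ and $B^{m_0}$.
Hence $F$ is free of rank two.

The total exponent of an element of $F$ is zero, so it is not conjugate in $\langle A^{m_0},B^{m_0}\rangle$ to a nonzero power of a generator.
Theorem~\ref{thm:free} therefore gives the positivity of entropy.
Finally, an alternating product of $s$ powers of $A$ and $B$ has the form $\Psi^{-i}(\Theta_s\MM_L^{m_s}\cdots\Theta_1\MM_L^{m_1})\Psi^j$ with $i,j\in\{0,1\}$.
The last assertion follows from \eqref{eq:growth}.
\end{proof}

\begin{rem}
The proof works for every $\Psi\in\Gamma$ with $\VC_\Psi\neq\varnothing$, for instance for every $\Psi$ with $Z_\Psi=X\times X$.
We do not know whether large powers of $\MM_L$ and $\Phi^{-1}\MM_L\Phi$ generate a free group for every non-standard $\Phi$.
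Corollary~\ref{cor:explicit} shows that their product always has positive entropy.
\end{rem}

\section{Applications to groups of autoequivalences}\label{sec:applications}

\subsection{The Tits alternative}

\begin{thm}\label{thm:tits}
Let $\Gamma\subset\Auteq(X)$ be a subgroup normalized by $\MM_L$ for some ample line bundle $L$.
Then $\Gamma$ is virtually solvable or contains a non-abelian free group.
\end{thm}
\begin{proof}
By Corollary~\ref{cor:free}, we may assume that $\Gamma\subset A(X)$.
The homomorphism $\Gamma\to\Aut(X)$ then has abelian kernel.
Every subgroup of $\Aut(X)$ is virtually solvable or contains a non-abelian free group \cite[Theorem 5.4]{Din}.
Either property passes from the image to $\Gamma$.
\end{proof}

Applying Corollary~\ref{cor:free} to the kernel of the action on $N(X)$ gives the following.

\begin{cor}\label{cor:torelli}
If some non-standard autoequivalence acts trivially on $N(X)$, then there is a non-abelian free group of autoequivalences acting trivially on $N(X)$ whose nontrivial elements all have positive categorical entropy.
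In particular, if the conjecture of Kikuta and Takahashi holds on $X$, then every autoequivalence acting trivially on $N(X)$ is standard.
\end{cor}

\subsection{Varieties with positive categorical entropy}

We will use two facts about $f\in\Aut(X)$.
First, $\hcat(f^*)=\htop(f)$ by \cite{KT}.
Second, $\htop(f)=0$ if and only if $f^*$ has spectral radius one on $\NS(X)_\RB$.
The latter follows from the Gromov--Yomdin theorem and the log-concavity of dynamical degrees (see \cite{Din}).

\begin{lem}\label{lem:standardzero}
If $\htop(f)=0$, then $\hcat(f^*\circ\MM_M[s])=0$ for every $M\in\Pic(X)$ and $s\in\ZZ$.
\end{lem}
\begin{proof}
Choose very ample line bundles $L_1,\dots,L_t$ generating $\NS(X)$.
The $k$-th iterate of the functor sends each summand of $G$ to a shift of a line bundle whose class in $\NS(X)_\RB$ grows at most polynomially in $k$.
We can write this line bundle as $P\otimes\bigotimes_iL_i^{a_i}$, with $P\in\Pic^0(X)$ and with polynomially bounded exponents.
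By semicontinuity, $\norm P$ is bounded on $\Pic^0(X)$.
Lemma~\ref{lem:flag}, applied to each $L_i$, shows that the iterates of $G$ have polynomially bounded norm.
\end{proof}

\begin{thm}\label{thm:zero}
The following are equivalent.
\begin{enumerate}
\item $\hcat(\Phi)=0$ for every $\Phi\in\Auteq(X)$.
\item $\Auteq(X)=A(X)$, and $\htop(f)=0$ for every $f\in\Aut(X)$.
\item $\Auteq(X)/\Auteq^0(X)$ is virtually nilpotent.
\end{enumerate}
If they hold, every Fourier--Mukai partner of $X$ is isomorphic to $X$.
\end{thm}
\begin{proof}
The implication (1)$\Rightarrow$(2) follows from Corollary~\ref{cor:free} and the equality $\hcat(f^*)=\htop(f)$.
Its converse follows from Lemma~\ref{lem:standardzero}.
Put
\[
\Pi=A(X)/\Auteq^0(X)=\bigl(\NS(X)\rtimes(\Aut(X)/\Aut^0(X))\bigr)\times\ZZ.
\]

Assume (2).
Let $\Lambda$ be $\NS(X)$ modulo torsion, and let $Q$ be the image of $\Aut(X)$ in $\GL(\Lambda)$.
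If $\lambda$ is an eigenvalue of an element of $Q$ congruent to the identity modulo $3$, then $(\lambda-1)/3$ is an algebraic integer all of whose conjugates have absolute value less than one.
Thus $\lambda=1$, and $Q$ has a unipotent subgroup of finite index.
By Kolchin's theorem, $\Lambda\rtimes Q$ is virtually nilpotent.
The map $\Pi\to(\Lambda\rtimes Q)\times\ZZ$ has finite kernel, since the stabilizer of an ample class in $\Aut(X)$ has finitely many components \cite{Lie}.
The centralizer of this kernel has finite index in $\Pi$, and is a central extension of a virtually nilpotent group.
This proves (3).

Assume (3).
The elements of $\Auteq^0(X)$ have zero entropy by Lemma~\ref{lem:standardzero}.
A free group as in Corollary~\ref{cor:free} would therefore embed in $\Auteq(X)/\Auteq^0(X)$.
Hence $\Auteq(X)=A(X)$, and $\Pi$ has a nilpotent subgroup of finite index.
Given $f\in\Aut(X)$, this subgroup contains $e\NS(X)$ and the class of $f^e$ for some $e>0$.
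Taking iterated commutators shows that $(f^e)^*-1$ is nilpotent on $\NS(X)_\QB$.
Thus $\htop(f)=0$, which proves (2).

The last assertion holds for every variety with $\Auteq(X)=A(X)$, by \cite{Fav,Kaw}.
\end{proof}

\subsection{Orbits in stability manifolds}

Let $m_\sigma$ denote mass with respect to a stability condition $\sigma$, and let $d_B$ be Bridgeland's generalized metric \cite{Bri}.
It satisfies $d_B(\sigma,\tau)\geq\abs{\log(m_\tau(E)/m_\sigma(E))}$ for all $E\neq0$.
The action of $\lambda\in\CB$ multiplies all masses by one positive constant.

Let $\MH_X$ be the set of numerical stability conditions satisfying the mass--Hom bound of Halpern-Leistner and Robotis.
It is nonempty by \cite{LLL,Che}.
For $\sigma\in\MH_X$, there is a constant $C$ with $\norm E\leq Cm_\sigma(E)$ for all $E$ \cite[Proposition 2.13]{HLR}.

\begin{cor}\label{cor:stab}
Let $F$ be the free group of Corollary~\ref{cor:free}, and let $\sigma\in\MH_X$.
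There is a constant $C$ such that
\[
d_B(\sigma,(w\sigma)\cdot\lambda)\geq\abs w\log2-C
\]
for all $w\in F$ and $\lambda\in\CB$.
\end{cor}
\begin{proof}
We have $m_{w\sigma}(E)=m_\sigma(w^{-1}E)$.
By Corollary~\ref{cor:free}, the ratio $m_{w\sigma}/m_\sigma$ is at least $c\,2^{\abs w}$ at $E_0$, and at most $c^{-1}2^{-\abs w}$ at $wE_0$.
After multiplication by any positive constant, one of these two bounds still holds.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{eg}\label{eg:spherical}
Let $E$ be a spherical object with $e=\dim\Supp E\geq1$.
The kernel of the twist $T_E$ is the cone of $E^\vee\boxtimes E\to\OO_\Delta$.
Its support $Z$ lies in $\Delta\cup(\Supp E)^2$, and contains $V\times V$ for each $e$-dimensional component $V$ of $\Supp E$.
Hence $\dim Z_k=e(k+1)$ for large $k$, and
\[
\hcat(T_E\circ\MM_L^m)=e\log m+O(1).
\]
For $E=\OO_X$ on a Calabi--Yau manifold, this agrees with Fan's formula \cite{Fan18}.

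Now let $X$ be a K3 surface and $\Phi=T_{\OO_X}^2$.
The cohomology sheaves of $\Phi(\OO_x)$ are $\OO_X$ and the ideal sheaf of $x$, so $\Omega_\Phi=X^\ZZ$.
Thus $\hcat(\Phi\circ\MM_L^m)=2\log m+O(1)$, although $\Phi\circ\MM_L^m$ acts unipotently on $N(X)$.
\end{eg}

\begin{eg}
The coefficient in Theorem~\ref{intro:A} need not be an integer for a general Fourier--Mukai functor.
Let $X=\PP^1$, and let $\Phi$ have any kernel with support $Z=(\{0\}\times X)\cup(X\times\{0\})$.
In a chain, one of every two consecutive points is $0$.
Hence $\dim Z_k=\lceil(k+1)/2\rceil$, and $\hcat(\Phi\circ\MM_L^m)=\frac12\log m+O(1)$.
\end{eg}

\begin{eg}
Let $X$ be a surface.
By Uehara's results \cite[Theorems 1.1 and 1.3]{Ueh}, $X$ has a non-standard autoequivalence if and only if one of the first three conditions below holds.
Theorem~\ref{intro:D} therefore shows that $X$ has an autoequivalence of positive categorical entropy if and only if at least one of the following holds.
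\begin{enumerate}
\item $K_X$ is numerically trivial.
\item $X$ has a relatively minimal elliptic fibration.
\item $X$ contains a $(-2)$-curve.
\item $X$ has an automorphism of positive topological entropy.
\end{enumerate}
\end{eg}

\end{document}
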